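\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Logarithmic forms and matrix choosability]{Logarithmic forms, products of linear forms, and matrix choosability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
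We prove DeVos's matrix choosability conjecture for lists of equal size: if $M$ is an invertible matrix over $\F_p$, with $p$ odd, and each coordinate of $x$ and of $Mx$ is given a list of $(p+3)/2$ allowed values, then some vector $x$ respects all of the lists. This size is optimal when $p\equiv 3 \pmod 4$. For a range of unequal list sizes, we obtain the conjectured bound plus one. These results follow from a theorem on the monomials of a product of independent linear forms in characteristic $p$, which we prove by degenerating complexes of logarithmic differential forms along the flats of a hyperplane arrangement.
\end{abstract}

\subjclass[2020]{Primary: 05E14, 11T06, 15A15, 14N20, 05C21}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $p$ be an odd prime, and let $M$ be an invertible $n\times n$ matrix over $\F_p$. We say that $M$ is \textbf{$(a,b)$-choosable} if, for all subsets $A_1,\dotsc,A_n$ of $\F_p$ of size at least $a$ and all subsets $B_1,\dotsc,B_n$ of size at least $b$, there is a vector
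$$x\in A_1\times\dotsb\times A_n\quad\text{with}\quad Mx\in B_1\times\dotsb\times B_n.$$
For $n=1$ and $1\le a,b\le p$, this holds exactly when $a+b\ge p+1$. DeVos conjectured that one more element is enough in every dimension: every invertible matrix should be $(k+2,p-k)$-choosable for every $k$ \cite{DeVos}. See also \cite[Section 1.3]{NPT1}.

This conjecture is a quantitative strengthening of the Alon--Jaeger--Tarsi conjecture, which asks, over any field with at least four elements, for a vector $x$ such that neither $x$ nor $Mx$ has a zero coordinate. Alon and Tarsi proved that statement for finite fields which are not prime \cite{AT}, and Nagy and Pach proved it over $\F_p$ for $p>61$, $p\neq 79$ \cite{NP}. To measure progress on DeVos's conjecture, Nagy, Pach, and Tomon \cite{NPT2} defined $h(p)$ to be the largest $k$ with the following property: for every $A\subset\F_p$ of size $k$ and every invertible matrix $M$, there is an $x$ such that no coordinate of $x$ or $Mx$ lies in $A$. They bounded $h(p)$ from below by a fixed power of $p$ for large $p$.

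For lists of equal size, DeVos's conjecture predicts that $a=b=(p+3)/2$ suffices. We prove this.

\begin{theorem}\label{thm:equal}
For every odd prime $p$, every invertible matrix over $\F_p$ is $\bigl(\frac{p+3}{2},\frac{p+3}{2}\bigr)$-choosable.
\end{theorem}

Because $(p+3)/2\le p-1$ for $p\ge5$, Theorem~\ref{thm:equal} contains the Alon--Jaeger--Tarsi conjecture over all of these prime fields. When $p\equiv 3\pmod 4$, the common size of the lists cannot be lowered, even if all of the lists coincide.

\begin{example}\label{ex:sharp}
Let $p=4q+3$, let $A=\{-q,\dotsc,q\}$, and let $M(x,y)=(x+y,x-y)$. The complement of $A$ has $(p+1)/2$ elements, which are represented by the integers within distance $q+\frac12$ of $p/2$. For two such integers $x$ and $y$, we have
$$|x+y-p|+|x-y|=2\max\bigl(|x-\tfrac p2|,\,|y-\tfrac p2|\bigr)\le 2q+1.$$
Therefore one of the coordinates of $M(x,y)$ lies in $A$.
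\end{example}

\begin{corollary}\label{cor:h}
If $p\equiv3\pmod 4$, then $h(p)=(p-3)/2$. If $p\equiv 1\pmod 4$, then $h(p)$ is either $(p-3)/2$ or $(p-1)/2$.
\end{corollary}

Theorem~\ref{thm:equal} can also be read as a Cauchy--Davenport theorem for a pair of bases. In his proof of the additive basis conjecture, Keevash shows that $N$ bases of $\F_p^n$, with a list of $a$ allowed coefficients for each vector, represent all of $\F_p^n$ if $N(a-1)\ge 2(p-1)$ \cite[Corollary 1.5]{Keevash}. For two bases, that condition forces every list to be all of $\F_p$. We replace $2(p-1)$ by $p+1$ in this case.

\begin{corollary}\label{cor:bases}
Let $v_1,\dotsc,v_{2n}$ be the concatenation of two bases of $\F_p^n$, and let $A_1,\dotsc,A_{2n}\subset\F_p$ have size at least $(p+3)/2$. Then every vector in $\F_p^n$ is of the form $\sum_i a_iv_i$ with $a_i\in A_i$.
\end{corollary}

For instance, a $4$-edge-connected graph has two edge-disjoint spanning trees \cite{NashWilliams,Tutte}. After orienting the graph, the boundaries of the edges of either tree form a basis for the functions from the vertices to $\F_p$ with sum zero. So every such function is the boundary of a flow chosen from arbitrary lists of size $(p+3)/2$ on the edges.

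\subsection{Lists of unequal size}

Theorem~\ref{thm:equal} is the case $m=2$ of the first part of the following result.

\begin{theorem}\label{thm:unequal}
Let $p$ be an odd prime, and let $M$ be an invertible matrix over $\F_p$.
\begin{enumerate}
\item For $2\le m\le p$, the matrix $M$ is $\bigl(\lceil p/m\rceil+1,\ p+1-\lfloor p/m\rfloor\bigr)$-choosable.
\item For $1\le k\le p-1$, the matrix $M$ is $\bigl(k+2+\bigl\lceil\frac{k(k+1)}{p-k}\bigr\rceil,\ p-k\bigr)$-choosable. In particular, it is $(k+3,p-k)$-choosable if $k(k+2)\le p$.
\item If $a,b\le p$ and $a+b\ge\frac76p+2$, then $M$ is $(a,b)$-choosable.
\end{enumerate}
\end{theorem}

For $2\le m<p$, the two sizes in (1) add up to $p+3$, while the conjectured sum is $p+2$. Part (2) shows that the conjectured size $k+2$ is sufficient up to an error of $1+o(k)$ when $k=o(p)$. We do not reach the sum $p+2$ for $1\le k\le p-3$, so DeVos's conjecture for unequal sizes remains open. See Remark~\ref{rem:limit}.

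\subsection{Monomials in products of independent linear forms}

As in \cite{AT}, we use the polynomial method to reduce choosability to the existence of a monomial with small exponents. Our main algebraic result produces such a monomial.

\begin{theorem}\label{thm:main}
Let $K$ be a field of characteristic $p$, and let $u,t,m$ be positive integers with
\begin{equation}\label{eq:bracket}
um\le p\le tm.
\end{equation}
If $L_1,\dotsc,L_r\in K[x_1,\dotsc,x_n]$ are linearly independent linear forms, then some monomial with all exponents at most $t$ has nonzero coefficient in $(L_1\dotsb L_r)^{u-1}$.
\end{theorem}

The closest earlier result is in characteristic $0$. There, Wu and Yang \cite[Theorem 1.2]{WY} proved a conjecture of Yu which gives the conclusion of Theorem~\ref{thm:main} with $t=u$; they also report an independent proof by Davis. Their hypothesis is a Hall-type condition on the supports of the $L_i$. As they point out, such a condition is not sufficient in any positive characteristic.

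Our starting point is the same as in \cite[Section 2]{WY}. We look for a logarithmic form, twisted by $(L_1\dotsb L_r)^u/(x_1\dotsb x_n)^t$, which has the same constant term as $\dlog x_1\wedge\dotsb\wedge\dlog x_n$. Raising the order of vanishing along a hyperplane meets an obstruction at each flat whose total weight is zero in $K$. This is the familiar resonance phenomenon for hyperplane arrangements; see \cite{ESV,Yuzvinsky}. In characteristic $p$, it occurs whenever the weight is a multiple of $p$, and we do not try to avoid these flats. Instead, we also allow corrections by forms which have no pole along some $x_j=0$, as these have constant term zero. We organize the corrections into a cube of complexes, and we show that the obstructions then lie in cohomological degree less than $n$. The linear independence of the $L_i$ and the inequalities \eqref{eq:bracket} enter only in this degree count.

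\medskip

Section~\ref{sec:forms} treats orders and initial forms of logarithmic forms and constructs a filtration indexed by flats. Section~\ref{sec:cubes} uses this filtration to prove a vanishing theorem for cubes of complexes. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main} and the deduction of the other results above.

\section{Logarithmic forms and initial forms}\label{sec:forms}

This section describes what is lost when a logarithmic form is required to vanish to one higher order along a hyperplane. The answer is Proposition~\ref{prop:filtration}. Throughout, $K$ is a field of characteristic $p$ and $V$ is a finite-dimensional vector space over $K$, whose elements we regard as linear forms.

\subsection{Orders and initial forms}

Let $\Omega_V=\Sym V\otimes\bigwedge V$ be the algebra of polynomial differential forms, and let $R_V$ be obtained from $\Omega_V$ by inverting the nonzero elements of $V$. We call the elements of $R_V$ \textbf{forms}. The exterior derivative $d$ makes $R_V$ a complex, with the $j$-forms in cohomological degree $j$. There is a second grading, which we simply call the \textbf{degree}, in which $v$ and $dv$ have degree $1$ for $v\in V$. It is preserved by $d$, and $\dlog v=dv/v$ has degree $0$. For a complex $C$ with such a grading, $H^j(C)_k$ denotes the degree $k$ part of $H^j(C)$.

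Let $W$ be a subspace of $V$. Choose a complement $W'$, which we identify with $V/W$, and choose bases of $W$ and $W'$. Give the basis vectors of $W$ and their differentials weight $1$, and give the basis vectors of $W'$ and their differentials weight $0$. The \textbf{order} $\ord_W\xi$ of $\xi\in\Omega_V$ is the least weight of a monomial in $\xi$, with $\ord_W0=\infty$. This is the largest $k$ such that $\xi$ lies in the $k$th power of the ideal generated by $W$ and $dW$. In particular, it is independent of the choices, and
\begin{equation}\label{eq:monotone}
\ord_W\xi\ge\ord_U\xi\quad\text{if }U\subset W\text{ and }\xi\in\Omega_V.
\end{equation}
We extend the order to $R_V$ by $\ord_W(\xi/g)=\ord_W\xi-\ord_Wg$. For nonzero $v\in V$, the order of $v$ is $1$ if $v\in W$ and is $0$ otherwise, and the order of $\dlog v$ is $0$.

Let $\sigma$ be an indeterminate with $d\sigma=0$. Multiplying $W$ by $\sigma$ and fixing $W'$ turns a form $\eta$ into a Laurent series in $\sigma$ of order $\ord_W\eta$. If $\ord_W\eta\ge k$, the \textbf{initial form} $\ini_W^k\eta$ is the coefficient of $\sigma^k$ in this series. It vanishes exactly when $\ord_W\eta>k$. Otherwise, it is computed by keeping the lowest weight terms of the numerator and of the denominator of $\eta$. The substitution is an algebra homomorphism which commutes with $d$. It follows that
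$$\ord_W(\eta\wedge\eta')\ge\ord_W\eta+\ord_W\eta'\quad\text{and}\quad\ord_W(d\eta)\ge\ord_W\eta,$$
and that taking initial forms is linear, multiplicative, and compatible with $d$ and with degrees.

The wedge product $R_W\otimes_KR_{W'}\to R_V$ is injective, as both sides are localizations of $\Omega_V$ at nonzerodivisors. We view $R_W\otimes R_{W'}$ as a subcomplex of $R_V$.

\begin{lemma}\label{lem:nested}
Let $U\subset W$ be subspaces of $V$.
\begin{enumerate}
\item If $\ord_W\eta\ge k$, then $\ord_U(\ini_W^k\eta)\ge\ord_U\eta$.
\item If $\alpha_i\in R_W$, and $\gamma_i\in R_{W'}$ are linearly independent over $K$, then $\ord_U(\sum_i\alpha_i\wedge\gamma_i)=\min_i\ord_U\alpha_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the basis of $W$ so that it contains a basis of $U$. For (1), we may assume that $\ord_W\eta=k$. Passing to the initial form discards some monomials of the numerator, which cannot lower its order along $U$. A linear factor of the denominator is unchanged if it lies in $W$. Otherwise it is replaced by a nonzero element of $W'$, and its order along $U$ stays equal to $0$.

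For (2), let $k$ be the minimum, which we may assume is finite, and use a complement of $U$ which contains $W'$. Then $\ini_U^k(\sum_i\alpha_i\wedge\gamma_i)=\sum_i\ini_U^k(\alpha_i)\wedge\gamma_i$, and this is a nonzero element of $R_W\otimes R_{W'}$.
\end{proof}

\subsection{Logarithmic forms}

An \textbf{arrangement} in $V$ is a finite set $E$ together with a nonzero vector $\ell_e\in V$ for each $e\in E$. Different elements may have proportional vectors. For $I\subset E$, let $V_I$ be the span of $\{\ell_e:e\in I\}$, let $\rk I=\dim V_I$, and write $\ord_I$ and $\ini_I$ for $\ord_{V_I}$ and $\ini_{V_I}$. A \textbf{flat} is a set $F\subset E$ which contains every $e$ with $\ell_e\in V_F$. An intersection of flats is a flat. The \textbf{contraction} by a flat $F$ is the arrangement $E\setminus F$ in $V/V_F$, given by the images $\bar\ell_e$ of the $\ell_e$.

For $T\subset E$, let $\Omega[T^{-1}]\subset R_V$ be obtained from $\Omega_V$ by inverting $\ell_e$ for $e\in T$. Let $\cL(T)$ be the algebra generated by $\Omega_V$ and the forms $\dlog\ell_e$ for $e\in T$. It is spanned by the products $\dlog\ell_I\wedge\xi$, where $I\subset T$, $\dlog\ell_I=\bigwedge_{e\in I}\dlog\ell_e$, and $\xi\in\Omega_V$. Every element of $\cL(T)$ has nonnegative order along every subspace.

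The converse below is an affine version of the classical fact that logarithmic forms on an arrangement are generated by the $\dlog\ell_e$; see \cite{Brieskorn,ESV}. We give a proof which works in any characteristic.

\begin{lemma}\label{lem:log}
Let $T\subset E$.
\begin{enumerate}
\item If $\eta\in\Omega[T^{-1}]$ has $\ord_I\eta\ge0$ for all nonempty $I\subset T$, then $\eta\in\cL(T)$.
\item Let $e\in T$, and suppose that no other vector of $T$ is proportional to $\ell_e$. Let $T'=T\setminus\{e\}$, and let $\overline{\cL}(T')$ be the algebra associated to the vectors $\bar\ell_f\in V/K\ell_e$ for $f\in T'$. Then the residue along $\ell_e=0$ is a surjection $\Res\colon\cL(T)\to\overline{\cL}(T')$ with kernel $\cL(T')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove both parts, for all $V$, by induction on $|T|$. There is nothing to prove if $T$ is empty. Let $e\in T$ and $T'=T\setminus\{e\}$. If $\ell_e$ is proportional to a vector of $T'$, then $\Omega[T^{-1}]=\Omega[T'^{-1}]$, and (1) follows by induction. So assume that it is not.

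Set $z=\ell_e$, and choose a complement $V'$ of $Kz$. Let $\eta$ be as in (1), and write
$$\eta=\dlog z\wedge\alpha+\gamma,$$
where $\alpha$ and $\gamma$ involve only differentials of elements of $V'$. A subspace $W$ containing $z$ is equal to $Kz\oplus(W\cap V')$, so orders along $W$ can be computed in a basis consisting of $z$ and a basis of $V'$. This gives $\ord_W\eta=\min(\ord_W\alpha,\ord_W\gamma)$. Taking $W=Kz$ shows that $\alpha$ and $\gamma$ lie in $\Omega[T'^{-1}]$. The residue $\Res\eta$ is the form $\bar\alpha$ obtained from $\alpha$ by setting $z=0$.

Let $I\subset T'$ be nonempty, and let $W=V_{I\cup\{e\}}$. Setting $z=0$ discards some monomials from the numerator of $\alpha$. A factor $\ell_f$ of the denominator lies in $W$ if and only if $\bar\ell_f$ lies in $W/Kz$. Therefore $\ord_{W/Kz}\bar\alpha\ge\ord_W\alpha\ge0$. By induction, $\bar\alpha\in\overline{\cL}(T')$.

Setting $z=dz=0$ maps $\cL(T')$ onto $\overline{\cL}(T')$. Choose $\theta\in\cL(T')$ mapping to $\bar\alpha$. Then $\alpha-\theta$ lies in the ideal of $\Omega[T'^{-1}]$ generated by $z$ and $dz$, so $\eta-\dlog z\wedge\theta$ lies in $\Omega[T'^{-1}]$. This form has nonnegative order along $V_I$ for each nonempty $I\subset T'$, so it lies in $\cL(T')$ by induction. This proves (1).

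The same argument applies to every $\eta\in\cL(T)$. If $\Res\eta=0$, then we can take $\theta=0$, so $\eta\in\cL(T')$. Conversely, forms in $\cL(T')$ have residue $0$. Finally, $\Res(\dlog z\wedge\theta)$ is the image of $\theta$ for any $\theta\in\cL(T')$, so $\Res$ is surjective.
\end{proof}

For $w\in\mathbb{Z}^E$ and $I\subset E$, set $w(I)=\sum_{e\in I}w_e$ and $\ell_I^w=\prod_{e\in I}\ell_e^{w_e}$. Let $\one_I$ be the indicator vector of $I$, and write $\one_e$ for $\one_{\{e\}}$. For $T\subset E$ containing the support of $w$, the \textbf{twisted logarithmic complex} is
$$C(w,T)=\ell_E^w\,\cL(T).$$
It is a graded subcomplex of $R_V$, because $d(\ell_E^w\eta)=\ell_E^w(d\eta+\sum_ew_e\dlog\ell_e\wedge\eta)$. As $\ord_F\ell_E^w=w(F)$ for a flat $F$, Lemma~\ref{lem:log}(1) gives
\begin{equation}\label{eq:orders}
C(w,T)=\{\eta\in\Omega[T^{-1}]:\ord_F\eta\ge w(F)\text{ for all nonempty flats }F\}.
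\end{equation}
In particular, $C(w,T)\subset C(w',T')$ if $w\ge w'$ and $T\subset T'$. For a flat $F$, let $C^F(w,T)$ be the twisted logarithmic complex of the contraction by $F$, formed using the restrictions of $w$ and $T$ to $E\setminus F$.

\subsection{A filtration indexed by flats}

Fix $e\in E$. We have
\begin{equation}\label{eq:raise}
C(w+\one_e,T\cup\{e\})=\{\eta\in C(w,T):\ord_F\eta>w(F)\text{ for all flats }F\ni e\}.
\end{equation}
If $e\in T$, this is immediate from \eqref{eq:orders}. If $e\notin T$, we also need to know that the left-hand side lies in $\Omega[T^{-1}]$. This holds because $w_e=0$ and $\ell_e\dlog\ell_e=d\ell_e$.

List the flats containing $e$ as $F_1,\dotsc,F_N$, in such a way that $F_i\subset F_j$ implies $i\le j$. Define graded subcomplexes
$$C_i=\{\eta\in C(w,T):\ord_{F_j}\eta>w(F_j)\text{ for all }j\le i\}.$$
Then $C(w,T)=C_0\supset C_1\supset\dotsb\supset C_N=C(w+\one_e,T\cup\{e\})$.

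For a flat $F$ containing $e$, consider the arrangement $F$ in $V_F$ and its twisted logarithmic complex $\ell_F^w\,\cL(T\cap F)\subset R_{V_F}$. Let $P_F(w,T)$ be the subcomplex consisting of the forms $\alpha$ of degree $w(F)$ such that
$$\ord_G\alpha>w(G)\quad\text{for all flats }G\text{ with }e\in G\subsetneq F.$$
Apart from $e$, this complex depends only on the restrictions of $w$ and $T$ to $F$. It vanishes in cohomological degrees larger than $\rk F$.

\begin{example}
Suppose that $F=\{e\}$ is a flat, and let $s=w_e$. If $e\in T$, then $P_F(w,T)$ has basis $\ell_e^s$, $\ell_e^s\dlog\ell_e$, and $d$ sends the first basis vector to $s$ times the second. If $e\notin T$, then $P_F(w,T)=K$.
\end{example}

\begin{lemma}\label{lem:euler}
If $p$ does not divide $w(F)$, then $P_F(w,T)$ is acyclic.
\end{lemma}

\begin{proof}
Let $\iota$ be contraction with the Euler vector field on $R_{V_F}$, i.e., the antiderivation which kills functions and sends $dv$ to $v$. It preserves degrees and does not lower any order. Also $\iota(\dlog\ell_f)=1$, so $\iota$ preserves $P_F(w,T)$. By Cartan's formula, $d\iota+\iota d$ acts on forms of degree $k$ as multiplication by $k$. So multiplication by $w(F)$ on $P_F(w,T)$ is homotopic to zero.
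\end{proof}

\begin{proposition}\label{prop:filtration}
For $F=F_i$, the map $\ini_F^{w(F)}$ induces an isomorphism of graded complexes
$$C_{i-1}/C_i\cong P_F(w,T)\otimes C^F(w,T).$$
\end{proposition}

\begin{proof}
Write $\ini$ for $\ini_F^{w(F)}$, and let $V'$ be the chosen complement of $V_F$. The map $\ini$ is a map of graded complexes, and its kernel on $C_{i-1}$ is $C_i$. It remains to compute its image.

The complex $C(w,T)$ is spanned by the forms $\ell_E^w\dlog\ell_I\wedge\xi$, with $I\subset T$ and $\xi$ a monomial in the chosen bases and their differentials. The image of such a form under $\ini$ is $0$ unless $\xi\in\Omega_{V'}$, in which case it is
$$\pm\bigl(\ell_F^w\dlog\ell_{I\cap F}\bigr)\wedge\bigl(\bar\ell_{E\setminus F}^{\,w}\dlog\bar\ell_{I\setminus F}\wedge\xi\bigr).$$
So, for $\eta\in C_{i-1}$, we can write $\ini\eta=\sum_k\alpha_k\wedge\gamma_k$, where the $\alpha_k\in\ell_F^w\,\cL(T\cap F)\subset R_{V_F}$ have degree $w(F)$ and the $\gamma_k\in C^F(w,T)$ are linearly independent. A flat $G$ with $e\in G\subsetneq F$ precedes $F$ in the list. Lemma~\ref{lem:nested} therefore gives
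$$\ord_G\alpha_k\ge\ord_G(\ini\eta)\ge\ord_G\eta>w(G),$$
so $\alpha_k\in P_F(w,T)$.

For surjectivity, let $\alpha\in P_F(w,T)$, and let $\gamma=\bar\ell_{E\setminus F}^{\,w}\dlog\bar\ell_I\wedge\xi$, with $I\subset T\setminus F$ and $\xi\in\Omega_{V'}$. Such forms $\gamma$ span $C^F(w,T)$. Set $\widetilde\gamma=\ell_{E\setminus F}^w\dlog\ell_I\wedge\xi$. Then $\eta=\alpha\wedge\widetilde\gamma$ lies in $C(w,T)$, and $\ini\eta=\alpha\wedge\gamma$. We claim that $\eta\in C_{i-1}$.

Let $G=F_j$ with $j<i$. Then $G$ does not contain $F$, so $G\cap F$ is a flat with $e\in G\cap F\subsetneq F$. Write $\alpha$ as a polynomial form divided by a product of vectors $\ell_f$ with $f\in F$. Because $G$ and $G\cap F$ are flats, such a vector lies in $V_G$ if and only if it lies in $V_{G\cap F}$. So the denominator has the same order along $G$ as along $G\cap F$. Applying \eqref{eq:monotone} to the numerator, we obtain
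$$\ord_G\alpha\ge\ord_{G\cap F}\alpha>w(G\cap F).$$
Since $\ord_G\widetilde\gamma\ge w(G\setminus F)$, we have $\ord_G\eta>w(G)$, as claimed.
\end{proof}

\section{Cubes of complexes}\label{sec:cubes}

We now let the set of poles vary and bound the cohomology of the resulting total complex. For the rest of the paper, $u,t,m$ are positive integers which satisfy \eqref{eq:bracket}.

\subsection{The total complex of a configuration}

A \textbf{cube} on a finite set $Z$ is a family $(Q_D)_{D\subset Z}$ of graded complexes with commuting maps of graded complexes $Q_D\to Q_{D\cup\{z\}}$. Its \textbf{total complex} has terms
$$\Tot(Q)^j=\bigoplus_{D\subset Z}Q_D^{\,j+|Z\setminus D|}.$$
The differential is the sum, with the usual signs, of the differentials of the $Q_D$ and the maps of the cube. Thus $Q_Z$ is not shifted, and each element missing from $D$ lowers the cohomological degree by one. The functor $\Tot$ is exact.

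A \textbf{configuration} $(X,Y)$ in $V$ is an arrangement $E=X\sqcup Y$ such that the vectors of $X$ span $V$. The complexes
$$C(u\one_Y-t\one_D,\,D\cup Y),\qquad D\subset X,$$
together with the inclusions between them, form a cube on $X$. Let $\cK(X,Y)$ be its total complex. For $y\in Y$, repeated use of \eqref{eq:raise} shows that $\cK(X,Y)$ is a subcomplex of $\cK(X,Y\setminus\{y\})$.

If $F$ is a flat of $E$, then $(X\setminus F,Y\setminus F)$ is a configuration in $V/V_F$. We write $\cK^F$ for its total complex.

We next apply Proposition~\ref{prop:filtration} at all vertices of a cube simultaneously. Let $e\in E$ and $s\in\mathbb{Z}$, and set $Z=X\setminus\{e\}$ and $Y'=Y\setminus\{e\}$. For $D\subset Z$, let
$$w_D=s\one_e+u\one_{Y'}-t\one_D,$$
and let $T_D$ be the support of $w_D$. Define a cube $Q(e,s)$ on $Z$ by
$$Q(e,s)_D=C(w_D,T_D)\big/C(w_D+\one_e,T_D\cup\{e\}).$$

\begin{lemma}\label{lem:step}
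Suppose that $H^j(\Tot Q(e,s))_{pc}\neq0$ for some integer $c$. Then there are a flat $F$ containing $e$, a subset $J\subset Z\cap F$, and integers $b$ and $c'$ such that
\begin{gather}
pc'=s+u|Y'\cap F|-t|J|,\label{eq:resonance}\\
j\le b+\rk F-|Z\cap F|+|J|,\label{eq:position}
\end{gather}
and $H^b(\cK^F)_{p(c-c')}\neq0$.
\end{lemma}

\begin{proof}
Filter each $C(w_D,T_D)$ as in Proposition~\ref{prop:filtration}, using the same list of flats and the same complements for all $D$. For $z\in Z\setminus D$, we have $w_D\ge w_{D\cup\{z\}}$, so the inclusion from the vertex $D$ to the vertex $D\cup\{z\}$ respects the filtrations. We obtain a finite filtration of the cube $Q(e,s)$. For some flat $F\ni e$, the total complex of the corresponding subquotient has nonzero $H^j$ in degree $pc$.

At the vertex $D$, this subquotient is $P_F(w_D,T_D)\otimes C^F(w_D,T_D)$. The first factor depends only on $J=D\cap F$, and we denote it by $P_J$. The second factor depends only on $D\setminus F$.

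We identify the maps of this cube. If $z\in F$, then every form in $C(w_D,T_D)$ has order at least $w_D(F)>w_{D\cup\{z\}}(F)$ along $F$, so the map in the direction of $z$ is zero. If $z\notin F$, then $w_D(F)=w_{D\cup\{z\}}(F)$, so the isomorphisms of Proposition~\ref{prop:filtration} at the two vertices are induced by the same map. The map in the direction of $z$ is then the identity of $P_J$ tensored with the inclusion.

Because $Z\setminus F=X\setminus F$ and $Y'\setminus F=Y\setminus F$, the total complex of the subquotient is the direct sum over $J\subset Z\cap F$ of the complexes $P_J\otimes\cK^F$, with cohomological degrees lowered by $|Z\cap F|-|J|$. Choose a summand with nonzero $H^j$ in degree $pc$. By the K\"unneth formula, $P_J$ is not acyclic. It is concentrated in degree $s+u|Y'\cap F|-t|J|$, which must be a multiple $pc'$ of $p$ by Lemma~\ref{lem:euler}. As $P_J$ vanishes in cohomological degrees larger than $\rk F$, the K\"unneth formula also gives an integer $b$ which satisfies \eqref{eq:position} and has $H^b(\cK^F)_{p(c-c')}\neq0$.
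\end{proof}

\subsection{A vanishing theorem}

For a configuration $(X,Y)$ in $V$, set
$$\beta(X,Y)=2\dim V-|X|+|Y|-\rk Y.$$
This is $\dim V$, minus the dimension of the space of linear relations among $X$, plus the dimension of the space of linear relations among $Y$. In particular, it is equal to $\dim V$ when $X$ is a basis and $Y$ is independent.

Let $F$ be a flat. The image of $Y\setminus F$ in $V/V_F$ has rank at least $\rk Y-\rk F$. Writing $\beta^F$ for the value of $\beta$ on the contraction, we get
\begin{equation}\label{eq:beta}
\beta^F\le\beta(X,Y)-\rk F+|X\cap F|-|Y\cap F|.
\end{equation}

\begin{proposition}\label{prop:vanishing}
Let $(X,Y)$ be a configuration, let $\beta=\beta(X,Y)$, and let $c\in\mathbb{Z}$.
\begin{enumerate}
\item We have $H^j(\cK(X,Y))_{pc}=0$ for $j>\beta-mc$.
\item For $y\in Y$, we have $H^j\bigl(\cK(X,Y\setminus\{y\})/\cK(X,Y)\bigr)_{pc}=0$ for $j\ge\beta-mc$.
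\end{enumerate}
\end{proposition}

\begin{proof}
We induct on $\dim V$, and then on $|Y|$. If $V=0$, then $X$ and $Y$ are empty, $\beta=0$, and $\cK(X,Y)$ is a copy of $K$ in degree $0$ and cohomological degree $0$. So assume that $V\neq0$.

\medskip
\noindent\textbf{Proof of (2).} The quotient has a filtration whose subquotients are the complexes $\Tot Q(y,s)$ for $0\le s\le u-1$. Suppose that one of these has nonzero $H^j$ in degree $pc$, and take $F,J,b,c'$ from Lemma~\ref{lem:step}. Here $Z=X$. As $\rk F\ge1$, induction gives $b\le\beta^F-m(c-c')$. Combining this with \eqref{eq:position} and \eqref{eq:beta}, we obtain
\begin{equation}\label{eq:count}
j\le\beta-mc+\bigl(mc'-|Y\cap F|+|J|\bigr).
\end{equation}
On the other hand, \eqref{eq:resonance}, the inequality $s<u$, and \eqref{eq:bracket} give
$$pc'<u|Y\cap F|-t|J|\le\frac pm\bigl(|Y\cap F|-|J|\bigr).$$
So the term in parentheses in \eqref{eq:count} is a negative integer, and $j\le\beta-mc-1$.

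\medskip
\noindent\textbf{Proof of (1) when $Y\neq\emptyset$.} Choose $y\in Y$, and consider the exact sequence
$$H^{j-1}\bigl(\cK(X,Y\setminus\{y\})/\cK(X,Y)\bigr)_{pc}\to H^j(\cK(X,Y))_{pc}\to H^j(\cK(X,Y\setminus\{y\}))_{pc}.$$
If $j>\beta-mc$, then $j-1\ge\beta-mc$, so the first term vanishes by (2). Since $\beta(X,Y\setminus\{y\})\le\beta$, the last term vanishes by induction.

\medskip
\noindent\textbf{Proof of (1) when $Y=\emptyset$.} Choose $x\in X$, and let $Z=X\setminus\{x\}$. The maps of the cube in the direction of $x$ are injective. So $\cK(X,\emptyset)$ is quasi-isomorphic to the total complex of their cokernels
$$C(-t\one_{D\cup\{x\}},D\cup\{x\})\big/C(-t\one_D,D),\qquad D\subset Z,$$
which form a cube on $Z$. This cube has a filtration whose subquotients are the cubes $Q(x,s)$ for $-t\le s\le-1$, together with the cube
$$N_D=C(-t\one_D,D\cup\{x\})\big/C(-t\one_D,D).$$
We treat each subquotient separately.

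Suppose that $H^j(\Tot Q(x,s))_{pc}\neq0$ with $s<0$, and take $F,J,b,c'$ from Lemma~\ref{lem:step}. Now $|Z\cap F|=|X\cap F|-1$, so induction, \eqref{eq:position}, and \eqref{eq:beta} give
$$j\le\beta-mc+\bigl(mc'+|J|+1\bigr).$$
By \eqref{eq:resonance} and \eqref{eq:bracket}, we have $pc'<-t|J|\le-\frac pm|J|$. Therefore $mc'+|J|+1\le0$, and $j\le\beta-mc$.

Finally, we consider $N$. Let $F$ be the flat of rank $1$ which contains $x$. If $D$ meets $F$, then $\cL(D\cup\{x\})=\cL(D)$, so $N_D=0$. Otherwise, Lemma~\ref{lem:log}(2) shows that the residue along $\ell_x=0$ identifies $N_D$ with $C^F(-t\one_D,D)$. The residue lowers the cohomological degree by one, preserves the degree, anticommutes with $d$, and commutes with the maps of the cube. Each $D$ with $N_D\neq0$ is missing all $|F|-1$ elements of $Z\cap F$. Hence
$$H^j(\Tot N)_{pc}\cong H^b(\cK^F)_{pc},\quad\text{where }j=b+1-(|F|-1).$$
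As $Y$ is empty, $\beta^F=\beta-2+|F|$. If this cohomology group is nonzero, then induction gives $b\le\beta-2+|F|-mc$, i.e., $j\le\beta-mc$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The plan is to start with the form $\dlog x_1\wedge\dotsb\wedge\dlog x_n$, whose constant term is $1$, and to impose vanishing along the $L_i$ one at a time. Proposition~\ref{prop:vanishing}(2) says that each step is possible modulo the boundaries of the total complex. These boundaries have constant term $0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be the space of linear forms in $x_1,\dotsc,x_n$. Let $X$ be the arrangement $x_1,\dotsc,x_n$, and let $Y_i$ be the arrangement $L_1,\dotsc,L_i$, labeled by a set disjoint from $X$. Because $X$ is a basis and $Y_i$ is independent, $\beta(X,Y_i)=n$. Proposition~\ref{prop:vanishing}(2), with $c=0$ and $j=n$, shows that each map in the sequence
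$$H^n(\cK(X,Y_r))_0\to H^n(\cK(X,Y_{r-1}))_0\to\dotsb\to H^n(\cK(X,\emptyset))_0$$
is surjective.

These complexes vanish in cohomological degrees larger than $n$. Their terms in cohomological degree $n$ consist of the $n$-forms at the vertex $X$. Their terms in cohomological degree $n-1$ consist of the $(n-1)$-forms at the vertex $X$ and the $n$-forms at the vertices $X\setminus\{x_j\}$. The form $\omega=\dlog x_1\wedge\dotsb\wedge\dlog x_n$ lies in $C(-t\one_X,X)$ and has degree $0$, so it defines a class in $H^n(\cK(X,\emptyset))_0$. Lifting this class gives an identity
\begin{equation}\label{eq:identity}
\omega=\eta+d\xi+\zeta_1+\dotsb+\zeta_n,
\end{equation}
where $\eta\in C(u\one_{Y_r}-t\one_X,X\cup Y_r)$, $\xi\in\Omega[X^{-1}]$, and $\zeta_j\in\Omega[(X\setminus\{x_j\})^{-1}]$.

Every $n$-form in $\Omega[X^{-1}]$ is equal to $g\,\omega$ for a unique Laurent polynomial $g$. We call the constant term of $g$ the constant term of the form. We have $d\xi=\bigl(\sum_jx_j\,\partial g_j/\partial x_j\bigr)\omega$ for some Laurent polynomials $g_j$, so $d\xi$ has constant term $0$. The form $\zeta_j$ has no pole along $x_j=0$, so its Laurent polynomial involves only positive powers of $x_j$, and it also has constant term $0$. By \eqref{eq:identity}, $\eta$ has constant term $1$.

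Every element of $\cL(X\cup Y_r)$ becomes a polynomial form after multiplication by $x_1\dotsb x_nL_1\dotsb L_r$. Therefore
$$\eta=\frac{H\cdot(L_1\dotsb L_r)^{u-1}}{(x_1\dotsb x_n)^t}\,\omega$$
for some polynomial $H$. The coefficient of $(x_1\dotsb x_n)^t$ in $H\cdot(L_1\dotsb L_r)^{u-1}$ is then $1$, so some monomial of $(L_1\dotsb L_r)^{u-1}$ divides $(x_1\dotsb x_n)^t$.
\end{proof}

To pass to choosability, we use the Combinatorial Nullstellensatz \cite[Theorem 1.2]{Alon}: if $x_1^{a_1}\dotsb x_n^{a_n}$ has nonzero coefficient in a polynomial $f$ of degree $a_1+\dotsb+a_n$ over a field, and $A_1,\dotsc,A_n$ are subsets of the field with $|A_j|>a_j$, then $f$ is nonzero at some point of $A_1\times\dotsb\times A_n$.

\begin{proposition}\label{prop:choosable}
If $um\le p\le tm$, then every invertible matrix $M$ over $\F_p$ is $(t+1,p+1-u)$-choosable.
\end{proposition}

\begin{proof}
Let $L_1,\dotsc,L_n$ be the coordinates of $Mx$. Suppose that $|A_j|\ge t+1$ and, after shrinking the lists, that $|B_i|=p+1-u$. The top degree part of
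$$f=\prod_{i=1}^n\ \prod_{b\notin B_i}(L_i-b)$$
is $(L_1\dotsb L_n)^{u-1}$. By Theorem~\ref{thm:main} and the Combinatorial Nullstellensatz, $f(x)\neq0$ for some $x\in A_1\times\dotsb\times A_n$. Then $L_i(x)\in B_i$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:equal} and \ref{thm:unequal}]
For (1), apply Proposition~\ref{prop:choosable} with $u=\lfloor p/m\rfloor$ and $t=\lceil p/m\rceil$. The case $m=2$ is Theorem~\ref{thm:equal}.

For (2), let $u=k+1$ and $m=\lfloor p/u\rfloor$. Then $m\ge(p-k)/(k+1)$, so \eqref{eq:bracket} holds with
$$t=\Bigl\lceil\frac{p(k+1)}{p-k}\Bigr\rceil=k+1+\Bigl\lceil\frac{k(k+1)}{p-k}\Bigr\rceil.$$

For (3), replacing $M$ by $M^{-1}$ exchanges $a$ and $b$, so we may assume that $a\le b$. Since $a+b\ge p+3$, the integer $u=p+1-b$ satisfies $1\le u\le(p-1)/2$. Let $m=\lfloor p/u\rfloor\ge2$ and $t=\lceil p/m\rceil$. Then $u>p/(m+1)$, so
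$$t-u<\frac{p}{m(m+1)}+1\le\frac p6+1.$$
The hypothesis says that $a\ge u+p/6+1$. Hence $a>t$, and Proposition~\ref{prop:choosable} applies.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:h} and \ref{cor:bases}]
Theorem~\ref{thm:equal} gives $h(p)\ge(p-3)/2$. The set $A=\{0,1,\dotsc,(p-1)/2\}$ and the $1\times1$ matrix $(-1)$ show that $h(p)\le(p-1)/2$. When $p\equiv3\pmod4$, Example~\ref{ex:sharp} shows that $h(p)<(p-1)/2$.

For Corollary~\ref{cor:bases}, let $M_1$ and $M_2$ be the matrices whose columns are the two bases, and let $v\in\F_p^n$. The equation $M_1x+M_2y=v$ is equivalent to $-M_2^{-1}M_1x=y-M_2^{-1}v$. Apply Theorem~\ref{thm:equal} to $-M_2^{-1}M_1$, with the lists for $y$ translated by the coordinates of $-M_2^{-1}v$.
\end{proof}

\begin{remark}\label{rem:limit}
DeVos's conjecture for all list sizes would follow from the conclusion of Theorem~\ref{thm:main} with $t=u<p$. Our argument does not give this when $u>1$, because then \eqref{eq:bracket} has no integer solution $m$. Integrality is what turns the strict inequality following \eqref{eq:count} into a gain of a whole cohomological degree, and the exact sequence in the proof of Proposition~\ref{prop:vanishing}(1) uses all of that gain. We also do not know which of the two values in Corollary~\ref{cor:h} occurs when $p\equiv1\pmod4$.
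\end{remark}

\end{document}
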